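\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Bd}{\mathsf B}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sos}{sos}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\conv}{conv}
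\setlist[enumerate]{itemsep=3pt,topsep=4pt,label=\textup{(\roman*)}}

\title{Sum-of-Squares on Tractable Constraint Languages:\\
Collapse to Local Consistency and Degree Automatability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the strength and the bit complexity of sum-of-squares (SoS)
proofs on the tractable side of the constraint satisfaction dichotomy.
If a finite constraint language has a cyclic polymorphism, every
$6d$-consistent instance has a degree-$2d$ pseudoexpectation. On each
unsatisfiable instance, SoS degree and consistency width therefore agree up
to absolute constant factors. Every other language has instances of bounded
SoS degree and polynomially large width.

We then answer O'Donnell's automatability question for all instances with an
idempotent cyclic polymorphism, over any finite domain. With $n$ variables
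and $q$ values, a degree-$2d$ proof of $f\ge0$ can be replaced by a
degree-$20d$ proof from the same axioms whose coefficients are at most
$2^{(nq)^{O(d)}}\norm f_1$. A rational proof of $f+\varepsilon\ge0$, and an
exactly feasible rational pseudoexpectation with a corresponding objective
guarantee, can be computed in time polynomial in $(nq)^d$ and the input
length. Earlier criteria required low-degree derivations of all vanishing
identities, which do not exist beyond bounded width. Finally, for every
fixed language with a cyclic polymorphism, refutability at exactly a
prescribed fixed degree is decidable in polynomial time.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}
Two questions govern the use of the sum-of-squares (SoS) hierarchy on a
family of problems: what does a given degree prove, and can the proof be
found? The second question is not settled by the size of the semidefinite
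program. O'Donnell~\cite{ODonnell} observed that a proof of low degree may
need coefficients with exponentially many bits, and this happens over
Boolean variables as well~\cite{RW,Hakoniemi}.

We study both questions for constraint satisfaction problems. A finite set
$\Gamma$ of relations on a finite domain defines the problem
$\mathrm{CSP}(\Gamma)$. This problem is in $\mathrm P$ if $\Gamma$ has a
\emph{cyclic polymorphism}, and is $\mathrm{NP}$-complete
otherwise~\cite{BK12,Bulatov,Zhuk}. If variables may also be assigned
constants, the dividing condition is an \emph{idempotent} cyclic
polymorphism. The tractable side contains the languages of bounded width,
which local consistency solves. It also contains linear equations over
finite rings, coset problems over finite groups, and many mixtures of these
types.

\paragraph{Earlier criteria.}
Raghavendra and Weitz~\cite{RW} bound the coefficients of a proof by
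averaging it over the solution set. They need every low-degree polynomial
that vanishes on this set to have a low-degree Nullstellensatz derivation.
Gribling, Polak and Slot~\cite{GPS} give related conditions for the moment
program. Bulatov and Rafiey~\cite{BR} work modulo a separately computed
basis of the vanishing ideal. Bortolotti, Mastrolilli and Vargas~\cite{BMV}
allow polynomial calculus derivations, and obtain automatability from the
original axioms for semilattice and dual-discriminator languages. Medians on
chains were added in~\cite{BM}. Our starting point is the recent work of
Mastrolilli~\cite{M26}. It allows two-sided SoS derivations, treats proof
search and moment optimization together, and applies to Min- and Max-closed
linear systems.

The criteria for proofs from the original axioms share an obstruction. They
ask the proof system to derive \emph{all} low-degree vanishing identities,
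including $1=0$ when the instance is unsatisfiable. Outside bounded width
this can require linear degree~\cite{TZ,AO}. For the same reason, the problem
of deciding degree-$2d$ refutability, posed in~\cite[Problem~1.5]{BMV}, is
solved there only for languages of bounded width.

The lower bounds of~\cite{TZ,AO} concern the worst instances of a language.
An instance-by-instance comparison of SoS with local reasoning is known for
parity constraints, by Grigoriev~\cite{Grigoriev} and
Schoenebeck~\cite{Schoenebeck}, whose pseudoexpectations are built from group
characters. An analogous comparison with the Weisfeiler--Leman algorithm
holds for graph isomorphism~\cite{AF}. A general tractable language has
neither characters nor a canonical distribution on its local solutions.

\paragraph{The common principle.}
Let $c$ be an idempotent cyclic operation of prime arity $p$ on a finite set
$A$. Extend it multilinearly to vectors indexed by $A$. On probability
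vectors, this means applying $c$ to independent samples. Counting the orbits
of the cyclic shift gives
\begin{equation}\label{eq:intro}
 c(u,\ldots,u)\equiv u\pmod p\qquad(u\in\Z^A).
\end{equation}
We use this congruence in two ways. First, it implies that only finitely
many distributions satisfy $c(\mu,\ldots,\mu)=\mu$. These \emph{stationary}
distributions replace the uniform distributions on cosets that are available
for linear equations. Second, it yields an interpolation procedure for
pseudoexpectations with controlled coefficients. We can then average a proof
over pseudoexpectations instead of solutions. The only identities that must
be derived are those already found by local consistency.

\paragraph{Contributions.}
For an unsatisfiable instance $\cP$, let $\sos(\cP)$ be the least even degree
of an SoS refutation. Let $\wid(\cP)$ be the least $k$ for which $\cP$ is not
$k$-consistent; this is essentially resolution width~\cite{AD}. We write
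$S_t$ for the set of degree-$t$ pseudoexpectations. Precise definitions are
in Section~\ref{sec:prelim}.

\smallskip
\emph{1. The strength of SoS on every tractable instance.}

\begin{theorem}[Collapse to local consistency]\label{thm:collapse}
Let $\Gamma$ be a finite constraint language.
\begin{enumerate}
\item If $\Gamma$ has a cyclic polymorphism, then for every $d\ge1$, every
$6d$-consistent instance has a degree-$2d$ pseudoexpectation. Every
unsatisfiable instance satisfies
\[
 \tfrac12\sos(\cP)\le\wid(\cP)\le3\sos(\cP).
\]
\item Otherwise there are unsatisfiable instances with arbitrarily many
variables $n$, with $\sos(\cP)=O(1)$ and $\wid(\cP)=n^{\Omega(1)}$.
\end{enumerate}
\end{theorem}

Thus the border of the CSP dichotomy is exactly the border at which SoS
becomes stronger than local consistency. This statement uses no complexity
assumption. On the tractable side, every width lower bound is an SoS lower
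bound. Sherali--Adams and real polynomial calculus lie between the two
systems up to constant factors in degree~\cite{AO,Berkholz}, so they collapse
as well.

\smallskip
\emph{2. Proof search and moment optimization.}

\begin{theorem}[Degree automatability]\label{thm:auto}
Let $\cP$ be an instance with $n$ variables over a domain of size $q\ge2$,
whose relations have a common idempotent cyclic polymorphism. Let $d\ge1$,
let $f$ be a rational polynomial of degree at most $2d$, and let
$\varepsilon>0$ be rational.
\begin{enumerate}
\item If $f\ge0$ has a degree-$2d$ proof, then it has a degree-$20d$ proof
whose entries have magnitude at most $2^{(nq)^{O(d)}}\norm f_1$. Under this
promise one can compute a rational degree-$20d$ proof of $f+\varepsilon\ge0$.
\item One can compute either a rational degree-$20d$ refutation, or a
rational $L\in S_{2d}$ with $L(f)\ge L'(f)-\varepsilon$ for every
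$L'\in S_{20d}$.
\end{enumerate}
Both algorithms take a number of bit operations polynomial in $(nq)^d$ and
in the encoding lengths of $\cP$, $f$ and $\varepsilon$. The implied
constants are absolute, and the algorithms are not given the polymorphism.
\end{theorem}

The instance may be satisfiable or not, and the proofs use only its original
axioms. Part~(i) establishes the form of O'Donnell's question called
property~(P) in~\cite{BMV} for every language on the tractable side of the
dichotomy with constants.

\smallskip
\emph{3. Refutability without a change of degree.}

\begin{theorem}[Exact decision]\label{thm:exact}
Fix $d\ge1$ and a finite language $\Gamma$ with a cyclic polymorphism. Whether
an instance of $\mathrm{CSP}(\Gamma)$ has a degree-$2d$ SoS refutation can be
decided in deterministic polynomial time.
\end{theorem}

This solves the decision problem of~\cite{BMV}, in the standard Boolean
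encoding, for every language on the tractable side.

\paragraph{Organization.}
Section~\ref{sec:prelim} gives the definitions and the results we quote.
Section~\ref{sec:stationary} studies stationary distributions.
Sections~\ref{sec:collapse}, \ref{sec:auto} and~\ref{sec:exact} prove the
three theorems in order. Appendix~\ref{app:tools} contains routine facts
about encodings, duality and cores.

\section{Preliminaries and conventions}
\label{sec:prelim}
An instance $\cP$ has variables $[n]$, a domain $D$ of size $q$, and a list of
constraints. Each constraint applies a relation of positive arity to a tuple
of variables. A \emph{partial assignment} is an element $\sigma\in D^T$ with
$T\subseteq[n]$; put $|\sigma|=|T|$. It is \emph{violating} if it assigns all
variables of some constraint and falsifies that constraint.

An operation $c:D^p\to D$ acts coordinatewise on every $D^T$. It is a
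\emph{polymorphism} if every relation is closed under it. It is
\emph{idempotent} if $c(a,\ldots,a)=a$, and \emph{cyclic} if $p\ge2$ and
$c(a_1,\ldots,a_p)=c(a_2,\ldots,a_p,a_1)$.

We write $\norm f_1$ for the sum of the absolute values of the coefficients of
$f$. The symbol $\Bd$ denotes a bound of the form $2^{(nq)^{O(d)}}$, with an
absolute implied constant that may change between occurrences. We often use
the following consequence of Cramer's rule. Suppose an integer matrix $A$ has
$(nq)^{O(d)}$ rows and columns and entries at most $\Bd$ in magnitude. If
$Ax=b$ is solvable, it has a solution with
$\norm x_\infty\le\Bd\norm b_\infty$.

\paragraph{Proofs and pseudoexpectations.}
We use Boolean variables $X_{i,a}$, meaning that variable $i$ has value $a$,
and put $X_\sigma=\prod_{i\in T}X_{i,\sigma(i)}$ for $\sigma\in D^T$. The
\emph{domain axioms} are
\[
 X_{i,a}^2-X_{i,a}=0,\qquad X_{i,a}X_{i,b}=0\quad(a\ne b),\qquad
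 \sum_aX_{i,a}-1=0.
\]
There is also an axiom $X_\sigma=0$ for every falsifying assignment $\sigma$
to the variables of a constraint. For even $t\ge2$, a degree-$t$ \emph{proof}
of $f\ge0$ is an identity $f=v^\top Gv+\sum_ju_jh_j$. Here $v$ lists the
monomials of degree at most $t/2$, $G\succeq0$, the $h_j$ are axioms, and
$\deg(u_jh_j)\le t$. Its \emph{entries} are the entries of $G$ and the
coefficients of the $u_j$. A \emph{refutation} is a proof of $-1\ge0$.

It is convenient to regard polynomials as functions on $D^n$. Let $\cF_t$ be
the span of the functions $X_\sigma$ with $|\sigma|\le t$, and let $\cV_t$ be
the span of the violating ones. A polynomial $f$ of degree at most $2d$ has a
degree-$2d$ proof exactly when, as a function,
\begin{equation}\label{eq:proof}
 f=\sum_jg_j^2+z,\qquad g_j\in\cF_d,\quad z\in\cV_{2d}.
\end{equation}
Restoring the domain axioms multiplies coefficient bounds by at most
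$(nq)^{O(d)}$; see Lemma~\ref{lem:domain}.

The set $S_{2d}$ consists of the linear functionals $L$ on $\cF_{2d}$ with
$L(1)=1$, $L(\cV_{2d})=0$ and $L(g^2)\ge0$ for all $g\in\cF_d$. It is compact
and convex, and it is empty exactly when there is a degree-$2d$ refutation
(Lemma~\ref{lem:duality}). We identify a functional $L$ on $\cF_t$ with its
\emph{local vectors} $L_T=(L(X_\sigma))_{\sigma\in D^T}$, $|T|\le t$. A family
of vectors arises in this way exactly when $L_{T'}$ is the marginal of $L_T$
whenever $T'\subseteq T$.

\paragraph{Local consistency.}
A \emph{$k$-strategy} is a family of sets $R_U\subseteq D^U$, $|U|\le k$,
containing no violating assignment, such that $R_{U'}$ is the projection of
$R_U$ whenever $U'\subseteq U$. Either all its sets are empty or none is. The
instance is \emph{$k$-consistent} if it has a nonempty $k$-strategy.

\emph{Propagation} starts with all $\sigma$ with $|\sigma|\le k$. It deletes
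$\sigma$ if (a) $\sigma$ is violating, (b) a restriction of $\sigma$ has been
deleted, or (c) $|\sigma|<k$ and all $q$ extensions of $\sigma$ to some
further variable have been deleted. Let $\cN_k$ be the set of assignments
that are eventually deleted.

\begin{lemma}[Propagation and its certificates]\label{lem:prop}
The surviving assignments form the largest $k$-strategy, and its sets are
closed under every idempotent polymorphism. For $\sigma\in\cN_k$, both
$X_\sigma\ge0$ and $-X_\sigma\ge0$ have degree-$2k$ proofs with integer
entries of magnitude at most $2^{(nq)^{O(k)}}$. They are computable in time
polynomial in $(nq)^k$ and the input length.
\end{lemma}
\begin{proof}
The survivors form a strategy because no rule applies to them. By induction,
no member of any strategy is deleted. If $c$ is an idempotent polymorphism,
the sets $c(R_U,\ldots,R_U)\supseteq R_U$ again form a strategy, so maximality
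gives closure.

As functions, $X_\sigma=X_\sigma^2$. For the other sign we follow the
deletions. In case (a), $X_\sigma$ is a multiple of an axiom. In case (b),
with deleted restriction $\tau$, use
$-X_\sigma=-X_\tau+(X_\tau-X_\sigma)^2$. In case (c), $-X_\sigma$ is the sum of
the functions $-X_\tau$ over the $q$ deleted extensions. There are at most
$(nq+1)^k$ deletions, and each multiplies the coefficient bound by $O(q)$.
\end{proof}

\paragraph{Results quoted from universal algebra.}
The first statement allows us to take the arity $p$ prime, with $q<p\le2q$.

\begin{theorem}[Barto--Kozik~\cite{BK12}]\label{thm:cyclic}
Relations on a $q$-element set with a common idempotent cyclic polymorphism
have one of every prime arity $p>q$.
\end{theorem}

The second is a case of the bounded width theorem~\cite{BK14} in the sharp
form of Barto~\cite{Barto}. It applies because symmetric idempotent
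operations are weak near-unanimity operations~\cite{MM}.

\begin{theorem}[Bounded width]\label{thm:bw}
Let $(Y_i)_{i\in I}$ be finitely many finite sets. For each $J\subseteq I$
with $1\le|J|\le3$, let $C_J\subseteq\prod_{i\in J}Y_i$ be nonempty, and
suppose that $C_{J'}$ is the projection of $C_J$ whenever
$\varnothing\ne J'\subseteq J$. Suppose that for every $r\ge3$ there are
idempotent operations $s_i:Y_i^r\to Y_i$, invariant under all permutations of
their arguments, that together preserve every $C_J$. Then some
$y\in\prod_iY_i$ has $y|_J\in C_J$ for all $J$.
\end{theorem}

The usual statement has a single domain. To obtain this version, let every
variable range over $\prod_iY_i$ and constrain only its own factor.

The last result is needed only for Theorem~\ref{thm:collapse}(ii). For
$\varphi:D^A\to D$ and $\pi:A\to A'$, write $\varphi^\pi(x)=\varphi(x\circ\pi)$
for $x\in D^{A'}$.

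\begin{theorem}[\cite{BK12,BOP}]\label{thm:minion}
If a finite language has no cyclic polymorphism, one can assign to each of its
polymorphisms $\varphi:D^A\to D$ an element $\xi(\varphi)\in A$ so that
$\xi(\varphi^\pi)=\pi(\xi(\varphi))$ for all $\pi$.
\end{theorem}

\section{Stationary distributions: finiteness and commutation}
\label{sec:stationary}
Throughout this section $c$ is an idempotent cyclic operation of prime arity
$p$ on a finite set $A$. For vectors $u^1,\ldots,u^p$ indexed by $A$, define
\[
 c(u^1,\ldots,u^p)(b)=\sum_{c(a_1,\ldots,a_p)=b}u^1(a_1)\cdots u^p(a_p).
\]
This extension is multilinear. On the sets $D^T$ it commutes with taking
marginals. A complex vector $u$ is \emph{stationary} if $c(u,\ldots,u)=u$.
Iterating polymorphisms on distributions is an idea of Kun and
Szegedy~\cite{KS}, and Brown-Cohen and Raghavendra~\cite{BCR} study the decay
of correlations under such iteration. We work with exact fixed points.

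\begin{lemma}[The congruence]\label{lem:frob}
For every $b\in A$, the polynomial $c(v,\ldots,v)(b)-v_b^p$ in the variables
$(v_a)_{a\in A}$ has all its coefficients divisible by $p$. In particular
\eqref{eq:intro} holds.
\end{lemma}
\begin{proof}
The cyclic shift permutes the tuples with $c(a_1,\ldots,a_p)=b$ and preserves
their monomials. Since $p$ is prime, nonconstant tuples lie in orbits of size
$p$. By idempotence the only constant one is $(b,\ldots,b)$. Fermat's little
theorem gives~\eqref{eq:intro}.
\end{proof}

\begin{lemma}[Finiteness]\label{lem:finite}
There are at most $p^{|A|}$ stationary vectors, and their coordinates are
algebraic numbers.
\end{lemma}
\begin{proof}
Call a monomial in the $v_a$ \emph{reduced} if all its exponents are less than
$p$. Define a linear map $\Psi$ on the rational polynomials of degree at most
$N$ as follows. It fixes reduced monomials. For any other monomial $m$, choose
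$b$ with $v_b^p\mid m$ and put
\[
 \Psi(m)=(m/v_b^p)\bigl(c(v,\ldots,v)(b)-v_b\bigr).
\]
The matrix of $\Psi$ is integral. By Lemma~\ref{lem:frob}, modulo $p$ it sends
each monomial to itself plus terms of lower degree. Its determinant is thus
$1$ modulo $p$, so $\Psi$ is surjective.

For nonreduced $m$, the polynomial $\Psi(m)$ vanishes at every stationary
vector. As $N$ is arbitrary, every rational polynomial agrees on the
stationary vectors with a rational combination of the $p^{|A|}$ reduced
monomials. Polynomials interpolate every function on a finite set, which gives
the count. The powers of $v_a$ are linearly dependent over $\Q$ on the
stationary vectors, which gives algebraicity.
\end{proof}

\begin{lemma}[Lifting]\label{lem:lift}
Let $R\subseteq D^U$ be closed under $c$, and let $R'$ be its projection to
$U'\subseteq U$. Marginals of stationary distributions are stationary. Every
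stationary distribution $\nu'$ on $R'$ is the marginal of a stationary
distribution on $R$.
\end{lemma}
\begin{proof}
The first claim holds because $c$ commutes with marginals. The distributions
on $R$ with marginal $\nu'$ form a nonempty compact convex set, which
$\nu\mapsto c(\nu,\ldots,\nu)$ maps into itself. Apply Brouwer's fixed point
theorem.
\end{proof}

\begin{lemma}[Closure of pseudoexpectations]\label{lem:tensor}
Let $c$ be a polymorphism of $\cP$. If $L^1,\ldots,L^p\in S_{2d}$, then the
local vectors $c(L^1_T,\ldots,L^p_T)$ define an element $c(L^1,\ldots,L^p)$ of
$S_{2d}$.
\end{lemma}
\begin{proof}
We have $X_\sigma\circ c=\sum X_{\sigma_1}\otimes\cdots\otimes X_{\sigma_p}$,
summed over the tuples with $c(\sigma_1,\ldots,\sigma_p)=\sigma$. The new
functional is therefore $f\mapsto(L^1\otimes\cdots\otimes L^p)(f\circ c)$. If
$\sigma$ is violating, so is some $\sigma_j$ in each summand. If $g\in\cF_d$,
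then $g\circ c\in\cF_d^{\otimes p}$, and a tensor product of positive
semidefinite forms is positive semidefinite.
\end{proof}

Under the uniform distribution on a subgroup of $G^U$, conditional
expectations onto different sets of coordinates commute. We now obtain the
same property for any stationary distribution, after enlarging the
probability space.

Let $\nu$ be a stationary distribution on $A=D^U$. Its \emph{tree process} is
a family of $A$-valued random variables $x_w$, indexed by the finite words $w$
over $[p]$. The variables at each fixed depth are independent with law $\nu$,
and $x_w=c(x_{w1},\ldots,x_{wp})$. Stationarity and Kolmogorov's theorem give
existence and uniqueness of the law. This is a recursive tree process in the
sense of~\cite{AB}.

Let $H(\nu)$ be its real $L^2$ space. For $T\subseteq U$, the variables
$x_w|_T$ form the tree process of the marginal $\nu_T$. Hence $H(\nu_T)$ is a
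closed subspace of $H(\nu)$. Let $E_T$ be the orthogonal projection onto it.

\begin{proposition}[Commutation]\label{prop:commute}
For all $T,T'\subseteq U$, we have $E_TE_{T'}=E_{T'}E_T$.
\end{proposition}
\begin{proof}
Write $H=H(\nu)$ and $M=E_TE_{T'}E_T$, so that $0\preceq M\preceq\Id$. The $p$
subtrees below the root are independent copies of the process, and together
they determine it. This identifies $H$ with $H^{\otimes p}$. The same is true
of the restricted processes. Hence the identification carries $E_T$ to
$E_T^{\otimes p}$, and $M^r$ to $(M^r)^{\otimes p}$ for every $r\ge1$.

Let $e_a\in H$ be the indicator that the root has value $a$. It is identified
with the sum of $e_{a_1}\otimes\cdots\otimes e_{a_p}$ over
$c(a_1,\ldots,a_p)=a$. Therefore the vector $u_r(a,b)=\ip{M^re_a}{e_b}$
satisfies
\[
 u_r(a,b)=\sum_{\substack{c(a_1,\ldots,a_p)=a\\c(b_1,\ldots,b_p)=b}}\
 \prod_{j=1}^pu_r(a_j,b_j).
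\]
In other words, $u_r$ is stationary for the coordinatewise operation on
$A\times A$. By Lemma~\ref{lem:finite}, the sequence $(u_r)_{r\ge1}$ takes only
finitely many values.

The spectral theorem gives $u_r(a,a)=\int_{[0,1]}\lambda^r\,d\omega_a(\lambda)$,
where $\omega_a$ is the spectral measure of $e_a$. If $\omega_a$ had mass in
$(0,1)$, this sequence would be strictly decreasing. So $\omega_a$ is
supported on $\{0,1\}$, and $M^2e_a=Me_a$.

Identify $H$ with $H^{\otimes p^N}$. Then $M^2$ and $M$ agree on all tensor
products of the $e_a$, and thus on all functions of the variables at depth
$N$. As $N$ varies, these functions are dense in $H$. Hence $M^2=M$.

Finally, $Mf$ is an orthogonal projection of $E_{T'}E_Tf$. Thus
\[
 \norm{E_{T'}E_Tf-Mf}^2=\norm{E_{T'}E_Tf}^2-\norm{Mf}^2
 =\ip{Mf}f-\ip{M^2f}f=0.
\]
So $E_{T'}E_T=M$ is self-adjoint, which is the claim.
\end{proof}

\section{The collapse theorem: from consistency to positivity}
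\label{sec:collapse}
Put $\cT=\{T\subseteq[n]:|T|\le2d\}$. We keep track of the supports of the
local distributions, since Section~\ref{sec:auto} will need them.

\begin{theorem}[Pseudoexpectations supported on a strategy]\label{thm:construct}
Let $(R_U)$ be a nonempty $6d$-strategy whose sets are closed under an
idempotent cyclic operation $c$ of prime arity. There is $L\in S_{2d}$ such
that, for all $T,T'\in\cT$, the vectors $L_T$ and $L_{T'}$ are marginals of one
probability distribution on $R_{T\cup T'}$.
\end{theorem}

\subsection{Proof of the construction}
\begin{proof}[Proof of Theorem~\ref{thm:construct}]
We choose compatible stationary distributions by solving an auxiliary finite
CSP. We then show that every such choice is positive semidefinite.

\paragraph{1. Form the auxiliary instance.}
For $|U|\le6d$, let $Y_U$ be the set of stationary distributions on $R_U$. It
is finite by Lemma~\ref{lem:finite}. It is nonempty because point masses are
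stationary. For $J\subseteq\cT$ with $1\le|J|\le3$, let $U$ be the union of the
members of $J$, and put
\[
 C_J=\{(\nu_T)_{T\in J}:\nu\in Y_U\}\subseteq\prod_{T\in J}Y_T.
\]
By Lemma~\ref{lem:lift}, $C_{J'}$ is the projection of $C_J$ whenever
$\varnothing\ne J'\subseteq J$.

\paragraph{2. Find symmetric operations.}
Fix $r\ge3$. Consider all families $s=(s_U)_{|U|\le6d}$, where $s_U$ maps
$Y_U^r$ to the probability distributions on $R_U$, with three properties:
\begin{itemize}[itemsep=1pt]
\item $s_U$ is invariant under permutations of its arguments;
\item $s_U(\nu,\ldots,\nu)=\nu$;
\item for $U'\subseteq U$, the marginal of $s_U(\nu^1,\ldots,\nu^r)$ on $U'$ is
$s_{U'}(\nu^1_{U'},\ldots,\nu^r_{U'})$.
\end{itemize}
Because the $Y_U$ are finite, these families form a compact convex subset of a
finite-dimensional space. It is nonempty, since it contains the arithmetic
mean.

Replace every value $\rho$ of $s$ by $c(\rho,\ldots,\rho)$. This is a
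continuous map that preserves the three properties; the second uses the
stationarity of $\nu$. Brouwer's theorem gives a fixed family $s$. All its
values are stationary, so $s_U$ is an operation on $Y_U$. By the third
property, the operations $s_T$ preserve every $C_J$.

\paragraph{3. Solve the auxiliary instance.}
Theorem~\ref{thm:bw} gives $(\mu_T)_{T\in\cT}$ with $\mu_T\in Y_T$ such that any
three of these distributions are marginals of a stationary distribution on the
corresponding set $R_U$. In particular $\mu_{T'}$ is the marginal of $\mu_T$ for
$T'\subseteq T$. Thus $L_T=\mu_T$ defines a functional on $\cF_{2d}$. It is
normalized, vanishes on $\cV_{2d}$, and has the asserted couplings. It remains
to prove that $L(g^2)\ge0$ for $g\in\cF_d$.

\paragraph{4. Introduce transition operators.}
Let $I$ be the family of subsets of $[n]$ of size at most $d$. For $i\in I$, put
$H_i=H(\mu_i)$. Both $H_i$ and $H_j$ are subspaces of $H(\mu_{i\cup j})$. Let
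$P_{ji}:H_i\to H_j$ be the restriction of $E_j$, and put $Q_{ij}=P_{ij}P_{ji}$.
Then $P_{ji}^*=P_{ij}$ and $Q_{ii}=\Id$.

Given $i,j,l\in I$, Step~3 provides a stationary distribution $\nu$ on
$D^{i\cup j\cup l}$ with marginals $\mu_{i\cup j}$, $\mu_{i\cup l}$ and
$\mu_{j\cup l}$. The operator $P_{ji}$ depends only on the joint law of two
tree processes. Hence all transition operators among $i,j,l$ can be computed
in $H(\nu)$, where $E_i,E_j,E_l$ commute by Proposition~\ref{prop:commute}.
It follows that $Q_{ij}$ and $Q_{il}$ are commuting orthogonal projections on
$H_i$. It also follows that
\begin{equation}\label{eq:cocycle}
 P_{ji}Q_{il}=Q_{jl}P_{ji}=P_{jl}P_{li},
\end{equation}
since each of the three operators is the restriction of $E_iE_jE_l$ to $H_i$.

\paragraph{5. Write the quadratic form as a sum of squared norms.}
Order $I$ linearly, and define orthogonal projections on $H_i$ by
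\[
 \Pi_i^l=\prod_{h<l}(\Id-Q_{ih}).
\]
Telescoping gives
$\sum_lQ_{il}\Pi_i^l=\Id-\prod_h(\Id-Q_{ih})=\Id$, because $Q_{ii}=\Id$. The
first equality in~\eqref{eq:cocycle} gives $P_{li}\Pi_i^l=\Pi_l^lP_{li}$.
Consequently
\[
 P_{ji}=\sum_lP_{ji}Q_{il}\Pi_i^l=\sum_lP_{jl}P_{li}\Pi_i^l
       =\sum_lP_{lj}^*\,\Pi_l^l\,P_{li}.
\]
Write $g=\sum_{i\in I}g_i$, where $g_i$ depends only on the variables in $i$.
Regard $g_i$ as an element of $H_i$ by evaluating it at the root. Then
$L(g_ig_j)=\ip{P_{ji}g_i}{g_j}$, and so
\[
 L(g^2)=\sum_{l\in I}\Bigl\lVert\Pi_l^l\sum_{i\in I}P_{li}g_i\Bigr\rVert^2
 \ge0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:collapse}\textup{(i)}]
By Lemma~\ref{lem:core} and Theorem~\ref{thm:cyclic}, we may assume that the
polymorphism is idempotent and has prime arity. If $\cP$ is $6d$-consistent,
its largest $6d$-strategy is closed under the polymorphism by
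Lemma~\ref{lem:prop}. Theorem~\ref{thm:construct} gives an element of
$S_{2d}$, so there is no degree-$2d$ refutation. Hence
$\wid(\cP)\le3\sos(\cP)$. If $\cP$ is not $k$-consistent, the empty assignment
lies in $\cN_k$, and Lemma~\ref{lem:prop} gives a degree-$2k$ refutation.
\end{proof}

\subsection{Languages without a cyclic polymorphism}
For the converse we transport the pigeonhole principle by the standard
long-code reduction.

\begin{proof}[Proof of Theorem~\ref{thm:collapse}\textup{(ii)}]
Ben-Sasson and Wigderson~\cite[Section~4]{BSW} give bipartite graphs with $N+1$
pigeons, $N$ holes and at most five edges per pigeon, whose pigeonhole formula
$F$ requires resolution width $\Omega(N)$. The formula has a Boolean variable
$z_e$ for each edge. Its clauses say that every pigeon has a selected edge and
that no hole has two. Propagation translates into resolution, so $F$ is
$k$-consistent for some $k=\Omega(N)$.

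The formula has a refutation of degree at most ten. For a hole $h$, the
function $1-\sum_{e\ni h}z_e$ equals its own square modulo violating
monomials. For a pigeon $u$, the function $\sum_{e\ni u}z_e-1$ depends on at
most five variables and is nonnegative unless the clause of $u$ is violated.
The sum of all these functions is $-1$.

Call the variables and clauses of $F$ \emph{nodes}. Put $A_z=\{0,1\}$ for a
variable $z$, and let $A_C$ be the set of satisfying assignments of a clause
$C$. For each node $v$ create a block of variables $(v,x)$, $x\in D^{A_v}$.
Impose the constraints from $\Gamma$ which say that the values on this block
form a polymorphism $\varphi_v:D^{A_v}\to D$. If $z$ occurs in $C$, let
$\pi:A_C\to A_z$ be restriction, and identify $(z,x)$ with $(C,x\circ\pi)$. The
resulting instance $\cP$ has blocks of bounded size and $O(N^2)$ variables.

Take $\xi$ from Theorem~\ref{thm:minion}. Put $Z_z=\xi(\varphi_z)$ if $\varphi_z$
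is a polymorphism, and $Z_z=0$ otherwise. This is a Boolean function of
boundedly many variables of $\cP$. If $\varphi_C$ is a polymorphism, then
$\varphi_z=\varphi_C^\pi$ and $Z_z=\pi(\xi(\varphi_C))$ for all $z$ in $C$. So the
$Z_z$ can falsify $C$ only when a constraint on the block of $C$ is violated.
Substituting $Z_z$ for $z$ in the refutation of $F$ therefore gives a
refutation of $\cP$ of bounded degree.

Now fix a nonempty $k$-strategy for $F$, with $k\ge15$. A member $\sigma$ that
assigns all variables of a node $v$ gives $(v,x)$ the value $x(\sigma|_v)$.
Identified pairs receive equal values. This is clear for a single
identification. It extends along a chain of identifications, because $\sigma$
can be restricted to two nodes and then extended to an intermediate third.

Choose a representative pair for each variable of $\cP$. On any set of at most
$k/5-1$ variables, take all assignments obtained in this way from members of
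the strategy on the representative nodes. These sets project onto one another.
To check a constraint on a block $v$, extend $\sigma$ to $v$ and note that the
projection $x\mapsto x(\sigma|_v)$ is a polymorphism. Hence
$\wid(\cP)=\Omega(N)$.
\end{proof}

\section{Automatability: pseudoexpectations in place of solutions}
\label{sec:auto}
In this section $\cP$ has an idempotent cyclic polymorphism $c$ of prime arity
$p\le2q$, as Theorem~\ref{thm:cyclic} permits. Let $(R_U)$ be the largest
$10d$-strategy. For $t\le10d$, let $\cZ_t$ be the span of the $X_\sigma$ with
$\sigma\in\cN_{10d}$ and $|\sigma|\le t$. Deletion rules (a) and (b) give
\begin{equation}\label{eq:ideal}
 \cV_t\subseteq\cZ_t,\qquad
 \cZ_t\cdot\cF_{t'}\subseteq\cZ_{t+t'}\quad(t+t'\le10d).
\end{equation}
These spaces play the role that the truncated vanishing ideal has
in~\cite{RW,M26}. They can be much smaller than that ideal.

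\subsection{The moment body and its linear span}
Assume in this subsection that the strategy is nonempty. Let $W$ be the space
of families $y=(y_T)_{T\in\cT}$, with $y_T\in\R^{R_T}$, such that any two
vectors $y_T,y_{T'}$ are marginals of a real vector indexed by $R_{T\cup T'}$.
Each $y\in W$ is a functional on $\cF_{2d}$. The space $W$ is a coordinate
projection of the solution set of $(nq)^{O(d)}$ explicit linear equations with
coefficients $0,\pm1$. Define
\[
 K=\{L\in W\cap S_{2d}:\text{every }L_T\text{ is nonnegative}\}.
\]

\begin{lemma}[Properties of the body]\label{lem:body}
The set $K$ is compact and convex, and the following statements hold.
\begin{enumerate}
\item If $L^1,\ldots,L^p\in K$, then $c(L^1,\ldots,L^p)\in K$.
\item For $|U|\le4d$ and $\sigma\in R_U$, there is $L^\sigma\in K$ such that
$L^\sigma_T$ is the point mass at $\sigma|_T$ for every $T\in\cT$ contained in
$U$.
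\item If $g\in\cF_{2d}$ and $y(g)=0$ for all $y\in W$, then $g\in\cZ_{4d}$.
\item Every element of $S_{20d}$ restricts to an element of $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Compactness and convexity are inherited from $S_{2d}$. For (i), use
Lemma~\ref{lem:tensor} and apply $c$ to the vectors that witness membership in
$W$. For (ii), put
\[
 R^\sigma_V=\{\tau|_V:\tau\in R_{U\cup V},\ \tau|_U=\sigma\}\subseteq R_V
 \qquad(|V|\le6d).
\]
These sets form a nonempty $6d$-strategy, which is closed under $c$ by
idempotence. Apply Theorem~\ref{thm:construct} to it.

For (iii), every functional on $\cF_{4d}$ that vanishes on $\cZ_{4d}$ has local
vectors supported on the sets $R_U$. It thus restricts to an element of $W$
and annihilates $g$. Linear duality gives $g\in\cZ_{4d}$.

For (iv), let $L\in S_{20d}$ and $|\sigma|\le10d$. Then
$L(X_\sigma)=L(X_\sigma^2)\ge0$. If $\sigma\in\cN_{10d}$, then
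Lemma~\ref{lem:prop} gives $L(X_\sigma)=0$. So $L_U$ is a probability
distribution on $R_U$ whenever $|U|\le10d$.
\end{proof}

Part (ii) controls only two local vectors at a time. The next theorem controls
all of them simultaneously. Its proof resembles the interpolation theorem of
Baker and Pixley~\cite{BP}, with the congruence~\eqref{eq:intro} taking the
place of a majority operation.

\begin{theorem}[Quantitative spanning]\label{thm:span}
Every $y\in W$ can be written as $y=\alpha L^+-\beta L^-$, with $L^\pm\in K$,
$\alpha,\beta\ge0$ and
\[
 \alpha+\beta\le\Bd\max_T\norm{y_T}_1.
\]
\end{theorem}
\begin{proof}
For $y$ in the span of $K$, let $\norm y_K$ be the least possible
$\alpha+\beta$. Since $K$ is compact and convex, this is a norm. Multilinearity
and Lemma~\ref{lem:body}(i) give
\begin{equation}\label{eq:norm}
 \norm{y_T}_1\le\norm y_K,\qquad
 \norm{c(y^1,\ldots,y^p)}_K\le\prod_j\norm{y^j}_K.
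\end{equation}
List $\cT$ as $T_1,\ldots,T_s$, and abbreviate $y_{T_j}$ to $y_j$. Put
$m=q^{2d}$. We shall match the local vectors of $y$ in this order. Fix
$t\in[s]$ for the first three steps.

\paragraph{1. Interpolate on pairs.}
For $j<t$, view $R_{T_t\cup T_j}$ as the edge set of a bipartite graph with left
side $R_{T_t}$ and right side $R_{T_j}$. Let $U_t\subseteq\R^{R_{T_t}}$ consist
of the vectors that sum to zero on the left side of every connected component
of each of these graphs. If $y\in W$ and $y_1=\cdots=y_{t-1}=0$, then
$y_t\in U_t$. Indeed, the sums of $y_t$ and $y_j$ on the two sides of a
component are equal.

Let $u\in U_t$ be a nonzero integer vector, and let $j<t$. Then $u$ is a sum of
$\norm u_1/2$ differences of point masses, each within one component of the
$j$th graph. Join each such pair by a path of fewer than $2m$ edges, with
alternating signs. Adding the paths gives a vector $z$ on $R_{T_t\cup T_j}$
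with marginals $u$ and $0$ and with $\norm z_1\le m\norm u_1$. By
Lemma~\ref{lem:body}(ii), the element $v^j=\sum_\sigma z(\sigma)L^\sigma$
satisfies
\[
 v^j_t=u,\qquad v^j_j=0,\qquad\norm{v^j}_K\le m\norm u_1.
\]
Also put $v^0=\sum_{\sigma\in R_{T_t}}u(\sigma)L^\sigma$. Then $v^0_t=u$ and
$\norm{v^0}_K\le\norm u_1$.

\paragraph{2. Clear all earlier coordinates.}
Define
\[
 x^0=v^0,\qquad x^j=c(x^{j-1},v^j,\ldots,v^j)\quad(1\le j<t),
\]
and write $x(u)=x^{t-1}$. A local vector of $x^j$ is zero whenever the same
local vector of one of the arguments is zero. Hence $x(u)_j=0$ for all $j<t$,
and so $x(u)_t\in U_t$. By induction and Lemma~\ref{lem:frob}, the vector
$x^j_t$ is integral and
\[
 x^j_t=c(x^{j-1}_t,u,\ldots,u)\equiv c(u,\ldots,u)\equiv u\pmod p.
\]
The previous iterate occurs only once in each step. Thus~\eqref{eq:norm} gives
$\norm{x(u)}_K\le(m\norm u_1)^{ps}$.

\paragraph{3. Reach every vector of $U_t$.}
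Let $e=\dim U_t$. The space $U_t$ is the kernel of a $0/1$ matrix with at most
$m$ columns. By Cramer's rule it has a basis of integer vectors with entries at
most $m!$ in magnitude. These vectors, together with the integer points of
their fundamental parallelepiped, generate the lattice $\Lambda$ of all integer
points of $U_t$. All these generators have $\ell_1$ norm at most $m^2m!$.

If a vector of $\Lambda$ is divisible by $p$, the quotient again lies in
$\Lambda$. So the reduction of $\Lambda$ modulo $p$ has dimension $e$, and we can
choose generators $u^1,\ldots,u^e$ that are independent modulo $p$.

By Step~2, the integer vectors $x(u^1)_t,\ldots,x(u^e)_t$ are also independent
modulo $p$. They are therefore a basis of $U_t$. Moreover
$\norm{x(u^i)}_K\le(m^3m!)^{ps}\le\Bd$, which bounds their entries as well.
Cramer's rule now gives, for every $w\in U_t$, a combination $x$ of the
$x(u^i)$ with
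\begin{equation}\label{eq:triangular}
 x_1=\cdots=x_{t-1}=0,\qquad x_t=w,\qquad\norm x_K\le\Bd\norm w_1.
\end{equation}

\paragraph{4. Eliminate.}
Start with the residual $y$. For $t=1,\ldots,s$, subtract the element given
by~\eqref{eq:triangular}, taking for $w$ the $t$th local vector of the current
residual. This vector lies in $U_t$ by Step~1. Each subtraction multiplies the
largest local $\ell_1$ norm of the residual by at most $1+\Bd$, and the final
residual is zero. Hence $\norm y_K\le(1+\Bd)^s\max_T\norm{y_T}_1$. Since
$s\le(n+1)^{2d}$, this bound has the required form.
\end{proof}

\subsection{The dual conclusion: bounded certificates}
The argument follows the Gram-matrix reduction of~\cite{RW}; see
also~\cite[Lemma~3.1]{M26}. Theorem~\ref{thm:span} replaces the spectral bound
for the uniform distribution on solutions.

We quote the following search result~\cite[Lemma~D.1]{M26}. Suppose a rational
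system in $N$ Boolean variables has a real degree-$t$ proof of a rational
$f\ge0$ with entries bounded by a given rational $B\ge1$. Then a rational
degree-$t$ proof of $f+\varepsilon\ge0$ can be found in time polynomial in
$\binom{N+t}t$ and the encoding lengths of the system, $f$, $B$ and
$\varepsilon$.

\begin{proof}[Proof of Theorem~\ref{thm:auto}\textup{(i)}]
We first find a representation
\begin{equation}\label{eq:bounded}
 f=b^\top Gb+z,\qquad G\succeq0,\quad z\in\cZ_{5d},
\end{equation}
where $b$ is a vector of monomials of degree at most $d$ and the entries of $G$
are at most $\Bd\norm f_1$ in magnitude. If the strategy is empty, then
$\cZ_{5d}=\cF_{5d}$ and we take $G=0$. Assume it is nonempty, and start from any
proof~\eqref{eq:proof}.

Let $N_0=\{g\in\cF_d:y(g)=0\text{ for all }y\in W\}$. Choose monomials
$b_1,\ldots,b_e$ of the form $X_\sigma$, $|\sigma|\le d$, that give a basis of
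$\cF_d/N_0$. There are $y^1,\ldots,y^e\in W$ with $y^i(b_h)=\delta_{ih}$. Each is
found from a linear system with coefficients $0,\pm1$, so we may take its
entries to be at most $\Bd$ in magnitude.

By Theorem~\ref{thm:span}, $y^i=\alpha L^+-\beta L^-$ with $\alpha+\beta\le\Bd$.
Every $L\in K$ satisfies $L(g)^2\le L(g^2)$ for $g\in\cF_d$, and also
$\sum_jL(g_j^2)=L(f)\le\norm f_1$. Hence
\[
 \sum_jy^i(g_j)^2\le(\alpha+\beta)\sum_j
 \bigl(\alpha L^+(g_j^2)+\beta L^-(g_j^2)\bigr)\le\Bd\norm f_1.
\]
Put $g_j'=\sum_iy^i(g_j)b_i$. Then $\sum_j(g_j')^2=b^\top Gb$, where
$G_{ih}=\sum_jy^i(g_j)y^h(g_j)$. This matrix is positive semidefinite, and we
have just bounded its diagonal. Furthermore $g_j-g_j'\in N_0\subseteq\cZ_{4d}$
by Lemma~\ref{lem:body}(iii). By~\eqref{eq:ideal},
$g_j^2-(g_j')^2=(g_j-g_j')(g_j+g_j')$ lies in $\cZ_{5d}$. This
proves~\eqref{eq:bounded}.

Expand $z=f-b^\top Gb$ in the basis of Lemma~\ref{lem:domain}. Its coordinates
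are at most $\Bd\norm f_1$ in magnitude, and the generators of $\cZ_{5d}$ have
coordinates $0,\pm1$. Cramer's rule gives
\[
 z=\sum_{\sigma\in\cN_{10d}}\lambda_\sigma X_\sigma,\qquad
 |\lambda_\sigma|\le\Bd\norm f_1.
\]
Replace each summand by $|\lambda_\sigma|$ times the proof of the appropriate
sign of $X_\sigma$ from Lemma~\ref{lem:prop}. After restoring the domain axioms,
we have a degree-$20d$ proof with entries at most $\Bd\norm f_1$. This bound
depends only on $n,q,d,f$, so the quoted search result completes the proof.
\end{proof}

\subsection{The primal conclusion: exactly feasible moments}
We use the following form of the ellipsoid method~\cite{GLS}, proved
in~\cite[Lemma~C.6]{M26}. Suppose a compact convex set in $\R^e$ has a
polynomial-time exact rational separation oracle, lies in a ball of known radius
$r_1\ge1$ about the origin, and contains a ball of known radius $r_0\le1$ with
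unknown centre. Then one can compute a rational point of the set that maximizes
a rational linear function to within $\varepsilon$. The time is polynomial in
$e$, $\log(r_1/r_0)$ and the encoding lengths.

\begin{proof}[Proof of Theorem~\ref{thm:auto}\textup{(ii)}]
Run propagation with $k=10d$. If the strategy is empty, output the refutation
from Lemma~\ref{lem:prop}. Otherwise $K\ne\varnothing$ by
Lemma~\ref{lem:body}(ii). Rational elimination parametrizes
$\{y\in W:y(1)=1\}$ as $y^0+\sum_{i=1}^ez_iv^i$, where the $z_i$ are some of the
original coordinates. The data have $(nq)^{O(d)}$ bits. If $e=0$, return $y^0$.

In these coordinates $K\subseteq[0,1]^e$. Each $v^i$ lies in $W$ and has
$v^i(1)=0$. Theorem~\ref{thm:span} therefore gives $v^i=\alpha_i(L_i^+-L_i^-)$
with $0<\alpha_i\le\Bd$. If $|t_i|\le1/(2e\alpha_i)$ for all $i$, then
\[
 \frac1{2e}\sum_i(L_i^++L_i^-)+\sum_it_iv^i
\]
is a convex combination of the $L_i^\pm$. Thus $K$ contains a ball of radius
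$1/\Bd$ in the coordinates $z$.

The remaining constraints of $K$ are linear inequalities and one positive
semidefiniteness condition. Symmetric Gaussian elimination separates them
exactly~\cite[Lemma~B.4]{M26}. The ellipsoid method returns a rational
$L\in K\subseteq S_{2d}$ that maximizes $L(f)$ over $K$ to within $\varepsilon$.
Lemma~\ref{lem:body}(iv) gives the comparison with $S_{20d}$.
\end{proof}

\begin{remark}[Scope]
We have not optimized the factor ten in the degree, and we do not claim proof
search at the original degree. Our constraints are encoded by their forbidden
assignments, so the linear inequalities of unbounded arity in~\cite{M26} are a
different kind of input.

For a fixed finite $\Gamma$ on a rational domain, \cite{BMV} uses one variable
$x_i$ per CSP variable and interpolating polynomials for the constraints. The
substitution $x_i=\sum_aaX_{i,a}$ and Lagrange interpolation translate between
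the two encodings, and each translated axiom has a derivation of constant size.
The coefficient bound of Theorem~\ref{thm:auto}(i) therefore holds in that
encoding at degree $O(d)$, with constants depending on $\Gamma$.
\end{remark}

\section{Deciding refutability at the prescribed degree}
\label{sec:exact}
A nonempty spectrahedron need not contain any point with a short description.
For our languages, stationarity supplies such a point. We search for it with
the theorem of Gr\"otschel, Lov\'asz and
Schrijver~\cite[Theorem~6.4.1]{GLS}: emptiness of a rational polyhedron of known
facet complexity, given by a strong separation oracle, is decidable in
oracle-polynomial time. As in round-or-cut algorithms, we run it with the oracle
of a larger set.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
By Lemma~\ref{lem:duality}, we must decide whether $S_{2d}$ is empty. By
Lemma~\ref{lem:core} and Theorem~\ref{thm:cyclic}, we may assume that the
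polymorphism $c$ is idempotent and has prime arity.

\paragraph{1. Reduce to a $0/1$ polytope.}
For $T\in\cT$, let $F_T$ be the set of real stationary vectors indexed by $D^T$.
By Lemma~\ref{lem:finite}, these sets have bounded size, and all their
coordinates lie in a real number field $\mathbb K$ that depends only on $c$ and
$d$. For a vector $z=(z_{T,u})_{T\in\cT,\,u\in F_T}$, let $\Phi(z)$ be the family
of local vectors $\sum_uz_{T,u}u$. Let $M$ be the length of $z$, and put
\[
 C=\{z\in[0,1]^M:\Phi(z)\in S_{2d}\},\qquad C_0=\conv(C\cap\{0,1\}^M).
\]
If $C$ is nonempty, so is $S_{2d}$. Conversely, suppose $S_{2d}$ is nonempty. By
Lemma~\ref{lem:tensor} and Brouwer's theorem, it contains some $L$ with
$c(L,\ldots,L)=L$. Then $L_T\in F_T$ for all $T$, so $C_0$ is nonempty.

\paragraph{2. Separate over the rationals.}
Let $z$ be a rational query, which we may assume lies in the cube. Gaussian
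elimination over the fixed field $\mathbb K$ tests $z\in C$ in polynomial time,
since all intermediate entries are ratios of minors. If $z\notin C$, it gives an
inequality $a^\top x\le b$ over $\mathbb K$, of polynomial size, that is valid on
$C$ and has $\delta=a^\top z-b>0$.

The field norm bounds $\log(1/\delta)$ by a polynomial. Choose rational $a',b'$
of polynomial size with $\norm{a-a'}_1\le\delta/4$ and
$b+\delta/4\le b'\le b+\delta/2$. Then $a'^\top x\le b'<a'^\top z$ for all
$x\in C$. If $a'=0$, this shows that $C$ is empty, and we stop.

\paragraph{3. Run the polyhedral algorithm.}
The polytope $C_0$ has facet complexity polynomial in $M$. Run the algorithm
of~\cite{GLS} with the oracle from Step~2. If a query lies in $C$, stop and
report $S_{2d}\ne\varnothing$.

Otherwise every answer is a valid separation both for $C_0$ and for the empty
polytope. Correctness for the empty polytope forces the algorithm to report
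emptiness within its polynomial time bound. Correctness for $C_0$ then gives
$C_0=\varnothing$. By Step~1, $S_{2d}=\varnothing$.
\end{proof}

\section*{Declaration on the use of AI tools}
\addcontentsline{toc}{section}{Declaration on the use of AI tools}
This paper, including its proofs, was produced by an AI system. It has not been
refereed.

\appendix
\section{Encodings, duality and cores}
\label{app:tools}
These facts are standard. We prove them in the conventions used above.

\begin{lemma}[Reduction by the domain axioms]\label{lem:domain}
Fix $a_0\in D$. The $X_\sigma$ with $|\sigma|\le t$ that do not use the value
$a_0$ form a basis of $\cF_t$. A polynomial $h$ of degree at most $t$ that is
zero as a function on $D^n$ is a combination of domain axioms of degree at most
$t$, with coefficients at most $(2q)^{O(t)}\norm h_1$ in magnitude.
\end{lemma}
\begin{proof}
Replace $X_{i,a_0}$ by $1-\sum_{a\ne a_0}X_{i,a}$. Then remove squares and
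products of two indicators of the same variable. These steps do not increase
degree, and each monomial is reduced in $(2q)^{O(t)}$ steps with unit
coefficients. What remains is a combination of the stated $X_\sigma$. They are
independent: evaluating them at the assignments obtained by extending each
$\sigma$ with $a_0$ gives a unitriangular matrix.
\end{proof}

This reduction expands a function of the variables in $T$ using only basis
elements supported within $T$. Hence a family of local vectors that is
consistent under marginals defines a functional on $\cF_t$, as stated in
Section~\ref{sec:prelim}.

\begin{lemma}[Duality]\label{lem:duality}
The set $S_{2d}$ is compact and convex. It is empty if and only if there is a
degree-$2d$ refutation.
\end{lemma}
\begin{proof}
For $|\sigma|\le2d$, write $X_\sigma=ab$ with $0/1$-valued $a,b\in\cF_d$. As
in~\cite[Lemma~A.4]{M26},
\[
 1\pm X_\sigma=\tfrac12\bigl((a\pm b)^2+(1-a)^2+(1-b)^2\bigr).
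\]
So $|L(X_\sigma)|\le1$ on the closed convex set $S_{2d}$. The identity also shows
that $1$ is an interior point of the cone of functions of the
form~\eqref{eq:proof}. If this cone omits $-1$, some nonzero functional is
nonnegative on it. That functional is positive at $1$, and normalizing it gives
an element of $S_{2d}$. Conversely, an element of $S_{2d}$ is nonnegative on the
cone, so the cone omits $-1$.
\end{proof}

\begin{lemma}[Passing to the core]\label{lem:core}
If $\Gamma$ has a cyclic polymorphism, there is $D'\subseteq D$ such that the
restrictions of its relations to $D'$ have an idempotent cyclic polymorphism.
Restricting an instance to $D'$ changes neither its $k$-consistency nor the
emptiness of $S_{2d}$, for any $k$ and $d$.
\end{lemma}
\begin{proof}
Choose a unary polymorphism $\eta$ with smallest image $D'$, and let $c$ be
cyclic. By minimality, $\alpha(a)=\eta(c(a,\ldots,a))$ permutes $D'$. Its inverse
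is one of its powers and so preserves the restricted relations. Then
$\alpha^{-1}\circ\eta\circ c$ is the required operation on $D'$.

Both $\eta:D\to D'$ and the inclusion $D'\to D$ send satisfying tuples to
satisfying tuples. Applying either map coordinatewise takes a nonempty strategy
to a nonempty strategy. It also takes a pseudoexpectation $L$ to the
pseudoexpectation whose value on $f$ is $L$ applied to the composition of $f$
with that map.
\end{proof}

\end{document}
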